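\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}

\title[Two damped modes stabilize Galerkin Euler]{Two damped modes stabilize the Galerkin Euler equations on a generic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

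\begin{abstract}
We study spectral Galerkin truncations of the incompressible Euler equations on a closed surface, driven by a constant force and by white noise on as few as two modes. For a generic metric in any conformal class, and for every size of the truncation, it is enough to damp the lowest and the highest mode. If the latter is damped strongly enough, the system has a unique stationary measure, which has exponential moments and attracts every initial state at an exponential rate. One damped mode is not enough. The nonlinearity is that of the Euler equations, with no splitting or randomization.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

A conservative system that is driven in some directions and damped in others can reach a statistical steady state only if its own dynamics carries the input to the damped directions. Two-dimensional turbulence is the standard example. Friction acts at the largest scales and viscosity at the smallest, while energy and enstrophy are expected to cross the undamped scales in between \cite{Fj53,Kr67}. A first test of this picture is whether a Galerkin truncation of the Euler equations, damped only at the two ends of its spectrum, has a steady state at all.

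Concretely, consider on $\R^d$ the equation
\begin{equation}\label{eq:sde}
dX=\big(B(X)-\Gamma X+\beta\big)\,dt+\sigma\,dW,
\end{equation}
where $B$ is quadratic and conserves $|x|^2$, and $\Gamma$ is nonnegative definite. If $\Gamma$ is invertible, then $|x|^2$ is a Lyapunov function. Otherwise one must find the solutions of $\dot x=B(x)$ that stay in $\ker\Gamma$ and show that the driven system leaves their neighborhood. Both tasks become difficult when the kernel is large.

Elgindi, Hu and \v{S}ver\'ak \cite{EHS17} studied the deterministic problem for two-dimensional Euler with finitely many undamped modes, and Williamson \cite{Wi19} gave abstract conditions for \eqref{eq:sde} to have a stationary measure. Bedrossian and Liss \cite{BL24} developed a criterion based on time-averaged coercivity. They verified it for Galerkin Navier--Stokes and other models with a small number of undamped modes. Bedrossian, Blumenthal, Callis and Liss \cite{BBCL24} treated generic members of an abstract class of Euler-type nonlinearities when more than a third of the modes are damped. They need only one damped mode if the nonlinearity is resampled at random times. Their theorems do not address the two-dimensional Euler equations, whose second conservation law confines them to a null subset of that class.

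The starting point of this paper is the work of Herzog and Mattingly \cite{HM25}. They showed that damping a fixed number of modes, at the two ends of the spectrum, stabilizes a \emph{random splitting} \cite{AMM23} of Galerkin Euler in any dimension. In such a splitting the three-mode interactions act one at a time, in random order and for random durations, and the proof uses favorable orderings. Removing the randomization is not a formality. For instance, \cite{HM25} also stabilizes the split Lorenz '96 system by damping $x_1$ alone. The unsplit nonlinearity in dimension six, however, conserves $(x_2+x_5)^2+(x_3-x_6)^2$, on which that damping has no effect.

We prove the unsplit counterpart of the Euler theorem of \cite{HM25} on generic surfaces. Fix any conformal class on a closed oriented surface, choose a generic metric in it, and truncate the Euler equations to the first $d\geq3$ eigenfunctions of the Laplacian. Theorem~\ref{thm:main} shows that damping modes $1$ and $d$, the latter strongly enough, makes \eqref{eq:sde} exponentially ergodic. The constant force is arbitrary, and the noise may act on any set of at least two modes. To our knowledge, this is the first result in which a bounded number of damped modes stabilizes arbitrarily large truncations of the Euler equations themselves. Two is the smallest possible number (Proposition~\ref{prop:one}).

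The proof has three parts. First, we show that the only solutions in the kernel of the damping are single eigenfunctions. As in \cite{BBCL24}, this is a count of conditions against parameters. Here the count is made along an entire solution, using the growth of spaces of analytic functions under multiplication, and it closes in every dimension.

Second, we show that the system leaves these equilibria. The arguments of \cite{BBCL24} rest on hyperbolicity, which we do not have: an eigenfunction may be spectrally stable for the truncated flow. It is the damping that destabilizes it. A combination of energy and enstrophy is indefinite near each intermediate eigenfunction, and it increases when the top mode is damped. This is a dissipation-induced instability in the sense of Thomson, Tait and Chetaev \cite{BKMR94}, with the same sign that underlies selective decay \cite{FS84}. We turn it into a global Lyapunov function, using averaging correctors in the spirit of \cite{HaM09} and weights near the unstable sets in the spirit of \cite{CZH21}.

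Third, we show that actual surfaces are generic enough. For a generic metric, the eigenvalues and the structure constants of the Euler equations satisfy no polynomial relation (Theorem~\ref{thm:indep}). This continues a line of genericity results for eigenfunctions \cite{Uh76,PS10}.

The result has limits. It applies to arbitrarily small smooth perturbations of a flat torus or a round sphere, but not to those symmetric surfaces themselves, where the question remains open. We do not treat weak damping of the top mode, and our constants depend on $d$ and on the metric in a way that we do not track.

\vspace{1ex}
\noindent\textbf{Paper Organization:} Section~\ref{sec:general} proves ergodicity for quadratic systems with two conservation laws under a nondegeneracy assumption. Section~\ref{sec:euler} introduces the Galerkin Euler equations and states the main result. Section~\ref{sec:algebra} derives the assumption from algebraic independence of the coefficients, and Section~\ref{sec:metrics} proves this independence for generic metrics. The Appendix derives the Galerkin system.

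\section{General Results for Systems with Two Conservation Laws}\label{sec:general}

\subsection{Notation and statement}
Fix $d\geq3$, numbers $0<\lambda_1<\dots<\lambda_d$, and an alternating trilinear form $\theta$ on $\R^d$ with coefficients $\theta_{ijk}=\theta(e_i,e_j,e_k)$. Put $D=\diag(\lambda_j^{-1})$ and $a_{jk}=\lambda_j^{-1}-\lambda_k^{-1}$, and define $B$ by
\begin{equation}\label{eq:B}
\langle v,B(x)\rangle=\theta(v,Dx,x),\qquad\text{that is,}\qquad B_i(x)=\sum_{j<k}\theta_{ijk}a_{jk}x_jx_k .
\end{equation}
The flow $\varphi_t$ of $B$ conserves the \emph{enstrophy} $|x|^2$ and the \emph{energy} $\langle Dx,x\rangle$. It therefore conserves
\[
Q_k(x)=\langle D_kx,x\rangle=\sum_j a_{jk}x_j^2,\qquad D_k=D-\lambda_k^{-1}I .
\]
Every coordinate axis consists of equilibria. If $x=\xi e_k+y$ with $y\perp e_k$, then
\begin{equation}\label{eq:lin}
B(x)=\xi L_ky+B(y),\qquad (L_k)_{ij}=\theta_{ijk}a_{jk}\quad(i,j\neq k).
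\end{equation}
The matrix $L_k$ acts on $e_k^\perp$ and has trace zero, and $D_kL_k$ is antisymmetric.

\begin{assumption}\label{ass}
\emph{(A1)} Let $x(t)$ solve $\dot x=B(x)$ with $x_d\equiv0$. If also $x_1\equiv0$, or if $Q_k(x(0))=0$ for some $1<k<d$, then $x(0)$ lies on a coordinate axis.

\emph{(A2)} For every $k$, the eigenvalues of $L_k$ are simple, and its left and right eigenvectors have no vanishing coordinate.
\end{assumption}

We consider \eqref{eq:sde} with
\[
\Gamma=\diag(\gamma_1,0,\dots,0,\gamma_d),\qquad \sigma=\diag(\sigma_1,\dots,\sigma_d).
\]
Let $\LL$ be the generator and $\PP_t$ the Markov semigroup. Solutions are global because $\LL|x|^2\leq C(1+|x|^2)$.

\begin{theorem}\label{thm:general}
Suppose that Assumption~\ref{ass} holds. Fix $\gamma_1>0$, $\beta\in\R^d$, and $\sigma$ with at least two nonzero entries. There is $\gamma_*$ such that the following hold for every $\gamma_d\geq\gamma_*$.
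\begin{itemize}
\item[(i)] There are $\eta,\kappa,b>0$ and a smooth function $\VV\geq1$, with $\log\VV(x)=\eta|x|+O(\log|x|)$ as $|x|\to\infty$, such that
\[
\LL\VV\leq-\kappa\VV+b,\qquad\text{and hence}\qquad\PP_t\VV\leq e^{-\kappa t}\VV+b/\kappa .
\]
\item[(ii)] There is a unique stationary measure $\mu$. It satisfies $\int\VV\,d\mu<\infty$, and there are $\kappa',b'>0$ with $\|\PP_t(x,\cdot)-\mu\|_{TV}\leq b'e^{-\kappa't}\VV(x)$ for all $x$ and $t\geq0$.
\end{itemize}
\end{theorem}

In this section, positive constants $c,C$ may depend on $\theta,\lambda,\gamma_1,\beta,\sigma$, but \emph{not} on $\gamma_d$. Constants $c',C'$ may depend on $\gamma_d$ as well. So may the threshold in the phrase ``for large $|x|$'' and the terms $o(\cdot)$, which refer to $|x|\to\infty$. We call the indices $1<k<d$ \emph{undamped} and set
\[
\delta_k(x)=|x-x_ke_k|,\qquad\delta(x)=\min_{1<k<d}\delta_k(x).
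\]

\subsection{Averaging along the conservative flow}
For $x\neq0$ and $j\in\{1,d\}$ let
\[
m_j(x)=\int_0^1[\varphi_{t/|x|}(x)]_j^2\,dt,\qquad K_j(x)=\frac1{|x|}\int_0^1(1-t)[\varphi_{t/|x|}(x)]_j^2\,dt .
\]
Since $\varphi_{t/|x|}(x)=|x|\varphi_t(x/|x|)$, these functions are smooth and positively homogeneous of degrees two and one. They are nonnegative and vanish on the undamped axes, so their gradients vanish there too. Thus
\begin{equation}\label{eq:Kbounds}
m_j\leq C\delta^2,\qquad K_j\leq C\delta^2/|x|,\qquad|\nabla K_j|\leq C\delta/|x|,\qquad|\nabla^2K_j|\leq C/|x| .
\end{equation}

\begin{lemma}[Observability]\label{lem:obs}
We have $m_1+m_d\geq c\,\delta^2$. Moreover, there is $\varepsilon>0$ such that, for each undamped $k$,
\[
m_d\geq c\,\delta_k^2\qquad\text{on}\quad\mathcal N_k=\{x:|Q_k(x)|\leq\varepsilon|x|^2\}.
\]
\end{lemma}

\begin{proof}
Take $|x|=1$. If $x=\xi e_k+y$ is near $\pm e_k$, then \eqref{eq:lin} gives $[\varphi_t(x)]_d=\langle e_d,e^{\pm tL_k}y\rangle+O(|y|^2)$ for $0\leq t\leq1$. By (A2), the first term vanishes identically only if $y=0$. Hence $m_d\geq c\delta_k^2$ in a neighborhood of $\pm e_k$.

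Solutions are analytic in time, so $m_j(x)=0$ implies $[\varphi_t(x)]_j\equiv0$. By (A1), $m_1+m_d$ vanishes only on the undamped axes. Likewise, on $\{Q_k=0\}$ the function $m_d$ vanishes only at $\pm e_k$, since $Q_k(e_l)\neq0$ for $l\neq k$. Compactness of the sphere finishes the proof.
\end{proof}

We now correct the conserved quantities by setting
\[
\widetilde\Omega=|x|^2-2\gamma_1K_1-2\gamma_dK_d,\qquad\widetilde Q_k=Q_k-2\gamma_1a_{1k}K_1-2\gamma_da_{dk}K_d .
\]

\begin{lemma}[Averaged drift]\label{lem:drift}
If $\gamma_d$ is large enough, then for large $|x|$ and each undamped $k$,
\begin{gather}
\LL\widetilde\Omega\leq-c\,\delta^2+C|x|,\qquad\LL\widetilde Q_k\geq-C(\delta^2+|x|),\label{eq:drift1}\\
\LL\widetilde Q_k\geq c\,\gamma_d\,\delta_k^2-C\quad\text{on }\mathcal N_k.\label{eq:drift2}
\end{gather}
\end{lemma}

\begin{proof}
Since $|x|$ is conserved, an integration by parts in $t$ gives $B\cdot\nabla K_j=m_j-x_j^2$. By \eqref{eq:Kbounds} and $|\Gamma x|\leq C'\delta$, it follows that $\LL K_j=m_j-x_j^2+o(1+\delta^2)$. Therefore
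\begin{align*}
\LL\widetilde\Omega&=-2\gamma_1m_1-2\gamma_dm_d+2\langle\beta,x\rangle+\textstyle\sum_j\sigma_j^2+o(1+\delta^2),\\
\LL\widetilde Q_k&=-2\gamma_1a_{1k}m_1+2\gamma_d|a_{dk}|m_d+2\langle\beta,D_kx\rangle+\textstyle\sum_j\sigma_j^2a_{jk}+o(1+\delta^2).
\end{align*}
Here we used $a_{dk}<0$. The claims follow from Lemma~\ref{lem:obs}, the bound $m_1\leq C\delta^2\leq C\delta_k^2$, and $|D_kx|\leq C\delta_k$.
\end{proof}

\subsection{Leaving an undamped axis}
The bound \eqref{eq:drift2} is useless within a bounded distance of the axis. There we use the noise.

\begin{lemma}[Excitation]\label{lem:seed}
Let $k$ be undamped and let $\gamma_d$ be large enough. There is a smooth function $\Phi_k$, defined for large $|x|$ and supported in $\{\delta_k\leq|x_k|\}$, such that
\[
0\leq\Phi_k\leq1,\qquad|\nabla\Phi_k|\leq C,\qquad\LL\Phi_k\geq\tfrac14-C\delta_k^2 .
\]
\end{lemma}

\begin{proof}
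Write $x=\xi e_k+y$ with $y\perp e_k$, and treat the two signs of $\xi$ separately. Let $\nu_0$ be an eigenvalue of $L_k$, with right and left eigenvectors $v$ and $\ell_0$. It is simple, so for large $|\xi|$ the matrix $\xi L_k-\Gamma$ on $e_k^\perp$ has an eigenvalue
\[
\nu(\xi)=\xi\nu_0-\frac{\ell_0\cdot\Gamma v}{\ell_0\cdot v}+o(1)
\]
with a left eigenvector $\ell(\xi)$ that is analytic in $1/\xi$ and tends to $\ell_0$. The dot denotes the bilinear pairing.

We claim that $\nu_0$ can be chosen so that $\re\nu(\xi)\geq0$ for large $|\xi|$. If $L_k$ has an eigenvalue off the imaginary axis, then it has eigenvalues on both sides because its trace is zero, and the claim is clear. Suppose that all eigenvalues are imaginary. Since $D_kL_k$ is antisymmetric, we may take $\ell_0=D_k\bar v$, and the eigenvectors form an orthogonal basis for the Hermitian form $D_k\bar v\cdot v$. This form is positive at $e_1$, so it is positive at some eigenvector $v$. For that $v$,
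\[
-\ell_0\cdot\Gamma v=\gamma_d|a_{dk}||v_d|^2-\gamma_1a_{1k}|v_1|^2 .
\]
This is positive for large $\gamma_d$, because $v_d\neq0$ by (A2). The claim follows. Note that $\nu_0$ was chosen independently of $\gamma_d$.

Some mode other than $k$ is forced, so by (A2) we can normalize $\sum_{j\neq k}\sigma_j^2|(\ell_0)_j|^2=1$. Put $z=\ell(\xi)\cdot y$ on the cone $|y|\leq|\xi|$. The first two derivatives of $\ell$ are at most $C'\xi^{-2}$. Hence, by \eqref{eq:lin}, for large $|x|$,
\[
|z|\leq C|y|,\qquad|\nabla z|\leq C,\qquad|\LL z-\nu(\xi)z|\leq C(1+|y|^2),
\]
and $G=\sum_j\sigma_j^2|\partial_jz|^2$ lies in $[\frac12,2]$. For $\Psi=|z|^2/(1+|z|^2)$, It\^o's formula gives
\[
\LL\Psi\geq\frac{2\re(\bar z\,\LL z)}{(1+|z|^2)^2}+G\,\frac{1-3|z|^2}{(1+|z|^2)^3}.
\]
The first term is at least $-C|y|-C|y|^2$, since $\re\nu\geq0$. The second is at least $G(1-6|z|^2)$. Thus $\LL\Psi\geq\frac14-C|y|^2$.

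Finally let $\Phi_k=\chi(|y|^2/\xi^2)\Psi$, where $0\leq\chi\leq1$ is smooth, equals one on $[0,\frac14]$ and vanishes on $[1,\infty)$. The derivatives of the cutoff contribute at most $C|x|$ to $|\LL\Phi_k|$. Wherever the cutoff differs from one we have $\delta_k\geq c|x|$, so the stated bound holds after enlarging $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
\begin{proof}[Proof of (i)]
Set $q_k=\widetilde Q_k+M\Phi_k$ for undamped $k$. First choose $M$ so that $M/4$ exceeds the additive constant in \eqref{eq:drift2} by one. Then choose $\gamma_*$ so large that, for $\gamma_d\geq\gamma_*$, the two preceding lemmas apply and
\begin{equation}\label{eq:q1}
\LL q_k\geq1+\delta_k^2\quad\text{on }\mathcal N_k
\end{equation}
for large $|x|$. This is possible because $c$ and $C$ do not depend on $\gamma_d$. Fix such a $\gamma_d$.

On the support of $\Phi_k$ we have $\delta_k=\delta$. Hence, for large $|x|$,
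\begin{equation}\label{eq:q2}
\begin{gathered}
\LL q_k\geq-C'(\delta^2+|x|),\qquad|q_k-Q_k|\leq C'|x|,\\
|q_k|+|\nabla q_k|^2\leq C'(1+\delta_k^2).
\end{gathered}
\end{equation}
For $A\geq1$ and $\eta\in(0,1)$, to be chosen, define for large $|x|$
\[
\VV=\exp\Big(\eta\sqrt{\widetilde\Omega}-\sum_{1<k<d}\arsinh(q_k/A)\Big).
\]
Extend $\VV$ to a smooth function on $\R^d$ with $\VV\geq1$. It has the stated growth, since $\widetilde\Omega=|x|^2+O(|x|)$.

Put $w_k=(A^2+q_k^2)^{1/2}$. We use $\LL\VV/\VV=\LL\log\VV+\frac12|\sigma\nabla\log\VV|^2$, the concavity of the square root, \eqref{eq:drift1} and \eqref{eq:q2}. They give
\[
\frac{\LL\VV}{\VV}\leq-c'\eta\frac{\delta^2}{|x|}+C'\eta+\sum_{1<k<d}T_k,\qquad T_k=-\frac{\LL q_k}{w_k}+C_1\frac{1+\delta_k^2}{w_k^2},
\]
where $c'$, $C'$ and $C_1\geq1$ do not depend on $A$ or $\eta$. Take $A=2C_1$. On $\mathcal N_k$, \eqref{eq:q1} and \eqref{eq:q2} give
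\[
T_k\leq-\frac{1+\delta_k^2}{2w_k}\leq-c_1
\]
for some $c_1>0$. Off $\mathcal N_k$ we have $w_k\geq\varepsilon|x|^2/2$, so $T_k\leq C'(\delta^2+|x|)/|x|^2$.

Choose $\eta$ so that the term $C'\eta$ above is at most $c_1/2$. If $x$ is large and belongs to some $\mathcal N_k$, then $\LL\VV/\VV\leq-c_1/4$. If $x$ belongs to none, then $\delta\geq c|x|$ because $|Q_k|\leq C\delta_k^2$, and so $\LL\VV/\VV\to-\infty$. This proves (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Let $i\neq j$ be forced modes. By (A2), the vectors $L_i^ne_j$, $n\geq0$, span $e_i^\perp$. By \eqref{eq:lin}, the bracket of $e_i$ with the drift is an affine field with linear part $L_i$. Its iterated brackets with $e_j$ are the constant fields $\pm L_i^ne_j$. Thus the parabolic H\"ormander condition holds, and $\PP_t$ has a density that is jointly continuous in the two space variables \cite{IK74}.

Next replace the noise by a control. Short pulses approximate translations along $e_i$ and $e_j$. Holding $x_i$ at a large value $\xi$ for a time $t/\xi$, with $\xi$ of the sign of $t$, approximates $e^{tL_i}$ on $e_i^\perp$. By conjugation we approximate translations along all vectors $e^{tL_i}e_j$, and these span $e_i^\perp$. So any point can be steered arbitrarily close to any other in arbitrarily short time. It follows that $\PP_1(x,O)>0$ for every $x$ and every nonempty open set $O$.

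Choose balls $O,O'$ such that the density of $\PP_1$ is bounded below on $O\times O'$. The function $\PP_1(\cdot,O)$ is lower semicontinuous and positive. Therefore $\PP_2(x,\cdot)$ dominates a fixed multiple of Lebesgue measure on $O'$, uniformly for $x$ in any compact set. Together with (i), this is the hypothesis of Harris' theorem \cite{HaM11}, which gives (ii).
\end{proof}

\section{Galerkin Truncations of 2D Euler on a Surface}\label{sec:euler}

Let $(S,g_0)$ be a closed, connected, oriented Riemannian surface, with Laplacian $\Delta$ and area form $dA_0$. Let $\mathscr C=C^\infty(S;(0,\infty))$, a Baire space in the $C^\infty$ topology. For $\rho\in\mathscr C$, the nonzero eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ and the real eigenfunctions of the metric $\rho g_0$ satisfy
\begin{equation}\label{eq:eig}
-\Delta f_j=\lambda_j\rho f_j,\qquad\int_S f_jf_k\,\rho\,dA_0=\delta_{jk}.
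\end{equation}
The \emph{structure constants}
\begin{equation}\label{eq:theta}
\theta_{ijk}=\int_Sf_i\,df_j\wedge df_k
\end{equation}
are alternating by Stokes' theorem. As recalled in the Appendix, the Galerkin truncation of the Euler equations to vorticities $\sum_{j\leq d}x_jf_j$ is $\dot x=B(x)$, with $B$ given by \eqref{eq:B}.

\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
There is a residual set $\mathscr G\subset\mathscr C$ such that every $\rho\in\mathscr G$ has simple spectrum and the following property. Let $d\geq3$ and let $B$ be the Galerkin Euler nonlinearity of the metric $\rho g_0$ on the first $d$ modes. Fix $\gamma_1>0$, $\beta\in\R^d$, and a diagonal $\sigma$ with at least two nonzero entries. Then for all sufficiently large $\gamma_d$, equation \eqref{eq:sde} with
\[
\Gamma=\diag(\gamma_1,0,\dots,0,\gamma_d)
\]
satisfies conclusions \emph{(i)} and \emph{(ii)} of Theorem~\ref{thm:general}. In particular, it has a unique stationary measure, which has exponential moments and is approached exponentially fast from every initial state.
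\end{theorem}

In view of Theorem~\ref{thm:general}, this is a consequence of the next two results.

\begin{proposition}\label{prop:generic}
Let $0<\lambda_1<\dots<\lambda_d$. If the numbers $\theta_{ijk}$, $i<j<k\leq d$, are algebraically independent over $\K=\Q(\lambda_1,\dots,\lambda_d)$, then Assumption~\ref{ass} holds.
\end{proposition}

\begin{theorem}\label{thm:indep}
For $\rho$ in a residual subset of $\mathscr C$, the spectrum is simple, and the numbers $\lambda_j$ and $\theta_{ijk}$, $i<j<k$, are algebraically independent over $\Q$.
\end{theorem}

\begin{remark}
The steady state carries the fluxes of the dual cascade. Let $\beta=0$, and let $I_E=\frac12\sum_j\sigma_j^2/\lambda_j$ and $I_\Omega=\frac12\sum_j\sigma_j^2$ be the input rates of half the energy and half the enstrophy. The two stationary balance equations give
\[
\frac{\gamma_1}{\lambda_1}\int x_1^2\,d\mu=\frac{\lambda_dI_E-I_\Omega}{\lambda_d-\lambda_1},\qquad\gamma_d\int x_d^2\,d\mu=\frac{\lambda_d(I_\Omega-\lambda_1I_E)}{\lambda_d-\lambda_1}.
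\]
For fixed forcing and $d\to\infty$, all of the energy therefore leaves through the lowest mode, while enstrophy leaves through the highest at the limiting rate $I_\Omega-\lambda_1I_E>0$. These identities are classical \cite{Fj53}. What Theorem~\ref{thm:main} supplies is the steady state to which they apply.
\end{remark}

The number of damped modes cannot be reduced.

\begin{proposition}\label{prop:one}
Suppose that Assumption~\ref{ass} holds, $\beta=0$, and at least two modes are forced. Suppose that $\Gamma$ damps only the mode $l$, and that $s=\sum_j\sigma_j^2a_{jl}\neq0$, which is automatic if $l\in\{1,d\}$. Then \eqref{eq:sde} has no stationary probability measure.
\end{proposition}

\begin{proof}
The form $Q_l$ does not involve $x_l$, so $\LL Q_l=s$. Started from $0$, the process therefore satisfies $\E Q_l(X_t)=st$. It also satisfies $\E|X_t|^4\leq Ct^2$. The continuity of the densities and the irreducibility shown above do not depend on $\Gamma$. So if a stationary measure existed, $X_t$ would converge in law by Doob's theorem. Then $|X_t|^2/t\to0$ in probability, and by the fourth moment bound also in mean. This contradicts $s\neq0$.
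\end{proof}

\section{Undamped Solutions of the Conservative Dynamics}\label{sec:algebra}

In this section we prove Proposition~\ref{prop:generic}, and we assume its hypothesis throughout.

\subsection{Preliminary observations}
We use two elementary facts. First, if $\mathcal A$ and $\mathcal B$ are nonzero finite-dimensional spaces of real-analytic functions on $\R$, then the span $\mathcal A\mathcal B$ of their products satisfies
\begin{equation}\label{eq:CD}
\dim\mathcal A\mathcal B\geq\dim\mathcal A+\dim\mathcal B-1 .
\end{equation}
Indeed, each space has a basis with distinct orders of vanishing at $0$, and orders add under multiplication.

Second, suppose that $N$ real numbers satisfy a linear system of rank $r$, possibly inhomogeneous, with coefficients in a subfield of $\R$. Then they generate an extension of that field of transcendence degree at most $N-r$. We read an identity between analytic functions of $t$ as the system formed by its Taylor coefficients.

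\subsection{The key lemma}

\begin{lemma}\label{lem:const}
Every solution of $\dot x=B(x)$ with $x_d\equiv0$ is constant.
\end{lemma}

\begin{proof}
Suppose that $x(t)$ is not constant. Let $V\subset e_d^\perp$ be the linear span of its orbit. Since $|x|$ is conserved, $m=\dim V\geq2$. The functions $x_1,\dots,x_{d-1}$ span a space $\mathcal F$ of dimension $m$. Choose a set $I$ of $m$ indices that give a basis of $\mathcal F$. The other $n=d-1-m$ functions span a subspace of some dimension $p\leq\min(m,n)$. Let
\[
r=\dim\operatorname{span}\{x_ix_j:i<j\}=\dim\operatorname{span}\{Dx(t)\wedge x(t):t\in\R\}.
\]
The two dimensions agree because the coordinates of $Dx\wedge x$ are $a_{ij}x_ix_j$. We have
\begin{equation}\label{eq:r}
r\geq m+p-1 .
\end{equation}
For $p\geq1$ this is \eqref{eq:CD}, applied to the products $x_ix_j$ with $i\in I$ and $j\notin I$. For $p=0$, multiply one basis function by the other $m-1$.

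The ratio of two basis functions is not constant, and $x(t)\mapsto\alpha x(\alpha t)$ preserves solutions. After a time shift and such a scaling, we may therefore assume that two of the numbers $x_i(0)$, $i\in I$, are rational.

\emph{First count.} The Taylor coefficients of $x(t)$ lie in the field generated by $\K$, the $\theta_{ijk}$ with $i,j,k<d$, and $x(0)$. The point $x(0)$ contributes at most $d-3$ to the transcendence degree. The identity $B_d(x(t))\equiv0$ is a linear system of rank $r$ over this field for the remaining coefficients $\theta_{djk}$. Algebraic independence forces $r\leq d-3$. By \eqref{eq:r},
\begin{equation}\label{eq:np}
n-p\geq1 .
\end{equation}

\emph{Second count.} The space $V$ is the graph of an $n\times m$ matrix of rank $p$. Its entries generate a field $\K_0$ of transcendence degree at most $p(m+n-p)$ over $\K$. Decompose orthogonally
\[
V+DV=V\oplus U,\qquad\R^d=V\oplus U\oplus Z .
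\]
Let $s=\dim U$, so that $\dim Z=n+1-s$. Choose bases of $V$, $U$ and $Z$ with entries in $\K_0$. In the resulting basis, the $\binom d3$ components of $\theta$ generate the same field over $\K_0$ as the $\theta_{ijk}$.

For $x\in V$ write $Dx=Px+Nx$ with $Px\in V$ and $Nx\in U$. The equations $\langle v,\dot x\rangle=\theta(v,Dx,x)$, $v\in V$, determine the solution. They involve only components of the types $VVV$ and $VVU$. Let $\K_1$ be generated by $\K_0$, these components, and $x(0)$. Then $\K_1$ contains all Taylor coefficients of $x(t)$, and $x(0)$ contributes at most $m-2$ to its transcendence degree. The condition $\dot x\in V$ imposes linear equations over $\K_1$ on the other components, in two separate groups.

For each basis vector $z$ of $Z$ we have $\theta(z,Dx,x)\equiv0$. This is a system of rank $r$ for the components of types $ZVV$ and $ZVU$ that contain $z$. Together, these systems have rank $(n+1-s)r$.

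For each basis vector $u_i$ of $U$ we have $\theta(u_i,Nx,x)\equiv-\theta(u_i,Px,x)$. The right side has coefficients in $\K_1$, and the left side involves the components of type $UUV$. Write $Nx(t)=\sum_j\nu_j(t)u_j$. The functions $\nu_j$ are linearly independent, since $N$ maps $V$ onto $U$. The left side equals
\[
\sum_{j\neq i}\nu_j(t)\,h_{ij}(t),\qquad h_{ij}=\theta(u_i,u_j,x(\cdot))=-h_{ji},
\]
and as the components vary, the $h_{ij}$ with $j<i$ range freely over $\mathcal F$. Fix $i\geq2$ and set $h_{i'j}=0$ for all $i'>i$. Then the expressions with index greater than $i$ vanish, while the $i$th ranges over $\mathcal F\cdot\operatorname{span}(\nu_1,\dots,\nu_{i-1})$. By this triangular structure and \eqref{eq:CD}, the second group has rank at least
\[
\sum_{i=2}^s(m+i-2)=(s-1)(m-1)+\tfrac12s(s-1).
\]
The right side is negative for $s=0$, so it is a valid lower bound in that case as well.

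By algebraic independence, the total rank cannot exceed the transcendence degree contributed by $V$ and $x(0)$. Using \eqref{eq:r}, we get
\[
(n+1-s)(m+p-1)+(s-1)(m-1)+\tfrac12s(s-1)\leq p(m+n-p)+m-2 .
\]
This rearranges to
\[
(n-p)(m-1)+\tfrac12(s-p)(s-p-1)+\tfrac12p(p-1)\leq m-2 .
\]
The last two terms on the left are nonnegative, and the first is at least $m-1$ by \eqref{eq:np}. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:generic}}
By Lemma~\ref{lem:const}, it suffices to check (A1) for equilibria. Let $x$ be an equilibrium with $x_d=0$ that lies on no axis, scaled so that one coordinate equals $1$. Then $Dx\wedge x\neq0$, so $\theta(\cdot,Dx,x)=0$ is a linear system of rank $d-2$ for $\theta$ over $\K(x)$. Hence the remaining $d-2$ coordinates of $x$ are algebraically independent over $\K$. In particular, $x_1\neq0$ and $Q_k(x)\neq0$ for $1<k<d$. This proves (A1).

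For (A2), fix $k$ and $l\neq k$. Consider the discriminant of the characteristic polynomial of $L_k$, the determinant $\det(e_l,L_ke_l,\dots,L_k^{d-2}e_l)$, and the same determinant for $L_k^T$. These are polynomials over $\K$ in the entries of the antisymmetric matrix $(\theta_{ijk})_{i,j\neq k}$, and none of them is the zero polynomial. For the discriminant, take a block diagonal matrix with suitable nonzero $2\times2$ blocks and at most one zero block of size one. For the determinants, order the indices starting from $l$ and take a tridiagonal matrix with nonzero off-diagonal entries. So all three numbers are nonzero. Thus the eigenvalues are simple, and no left or right eigenvector has a vanishing $l$th coordinate.\qed

\section{Structure Constants of a Generic Surface}\label{sec:metrics}

In this section we prove Theorem~\ref{thm:indep}. Integrals of functions are taken against $dA_0$.

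\subsection{Preliminary observations}
Fix $d$. The set of $\rho$ for which $\lambda_1,\dots,\lambda_d$ are simple is open and dense; compare \cite{Uh76}. Indeed, if $f,f'$ are orthonormal eigenfunctions for a multiple eigenvalue, then the perturbation $\rho+tff'$ splits that eigenvalue at first order, because $\int f^2f'^2\neq0$ by unique continuation. Finitely many such steps suffice.

Fix $\rho_*$ in this set. By the implicit function theorem, the solutions $(\lambda_j,f_j)\in\R\times W^{2,4}(S)$ of \eqref{eq:eig}, $j\leq d$, extend analytically to all $\rho$ in a small open $L^4$ ball around $\rho_*$. The $\lambda_j$ remain simple, positive and distinct. Let $\mathscr U$ be the convex set of all $\rho\in\mathscr C$ in this ball. Recall that $W^{2,4}(S)\subset C^1(S)$.

The main observation is that the value of $\rho$ at a point can be changed while almost nothing else changes. Take an isothermal coordinate $z$ centered at the point, so that $g_0=\rho_0|dz|^2$ and
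\begin{equation}\label{eq:iso}
4\partial\bar\partial f_j=-\lambda_j\rho_0\rho f_j .
\end{equation}
Let $\chi_\epsilon=\chi(|z|/\epsilon)$, where $\chi\geq0$ is a smooth cutoff equal to one near $0$, and set $\rho^\epsilon=\rho+\chi_\epsilon/\rho_0$. If $\rho\in\mathscr U$, then $\rho^\epsilon\in\mathscr U$ for small $\epsilon$, and $\rho^\epsilon\to\rho$ in $L^4$. Hence $\lambda_j^\epsilon\to\lambda_j$ and $f_j^\epsilon\to f_j$ in $C^1$. We also have
\begin{equation}\label{eq:hess}
\bar\partial^2f_j^\epsilon(0)\to\bar\partial^2f_j(0).
\end{equation}
To see this, let $w_\epsilon$ be the Newtonian potential of $\lambda_j^\epsilon f_j^\epsilon(0)\chi_\epsilon$. It tends to zero locally uniformly, and $\bar\partial^2w_\epsilon(0)=0$ because it is radial. Moreover,
\[
-4\partial\bar\partial(f_j^\epsilon-f_j-w_\epsilon)=\lambda_j^\epsilon\chi_\epsilon\,\big(f_j^\epsilon-f_j^\epsilon(0)\big)+\rho_0\rho\,(\lambda_j^\epsilon f_j^\epsilon-\lambda_jf_j)\to0\quad\text{in }C^{1/2}.
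\]
The interior Schauder estimate gives \eqref{eq:hess}.

\begin{lemma}[Separation]\label{lem:sep}
Suppose that $\rho G+H\equiv0$ in a chart for every $\rho\in\mathscr U$. Here $G$ and $H$ are functions depending on $\rho$, whose values at the center of each of the perturbations above converge to their unperturbed values as $\epsilon\to0$. Then $G\equiv H\equiv0$ for every $\rho\in\mathscr U$.
\end{lemma}

\begin{proof}
Evaluate the identity for $\rho^\epsilon$ at the center, let $\epsilon\to0$, and subtract the identity for $\rho$. This leaves $G/\rho_0=0$ at the center, which is arbitrary.
\end{proof}

\subsection{The key lemma}

\begin{lemma}\label{lem:poly}
Let $P$ be a real polynomial in the variables $\lambda_j$ and $\theta_{ijk}$ with indices at most $d$. If $P(\lambda(\rho),\theta(\rho))=0$ for all $\rho\in\mathscr U$, then the same is true of every partial derivative of $P$. Consequently $P=0$.
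\end{lemma}

\begin{proof}
Put $b_i=\partial P/\partial\lambda_i$, and let $T_{ijk}$ be the alternating extension of $\partial P/\partial\theta_{ijk}$, all evaluated at $(\lambda(\rho),\theta(\rho))$. Define the function $F_i$ and the number $c_i$ by
\[
F_i\,dA_0=\sum_{j<k}T_{ijk}\,df_j\wedge df_k,\qquad c_i=\int F_if_i .
\]
Let $u_i$ be the solution of $(-\Delta-\lambda_i\rho)u_i=F_i-c_i\rho f_i$ with $\int\rho f_iu_i=0$. It depends continuously on $\rho\in L^4$ as an element of $W^{2,4}$.

\emph{Step 1: the first variation.} Differentiating \eqref{eq:eig} in a smooth direction $h$ gives
\[
\dot\lambda_i=-\lambda_i\int hf_i^2,\qquad(-\Delta-\lambda_i\rho)\dot f_i=(\lambda_ih+\dot\lambda_i\rho)f_i,\qquad\int\rho f_i\dot f_i=-\frac12\int hf_i^2 .
\]
By \eqref{eq:theta} and an integration by parts,
\[
0=\dot P=\sum_i\Big(b_i\dot\lambda_i+\int F_i\dot f_i\Big)=\int h\sum_if_iv_i,\qquad v_i=\lambda_iu_i-\big(b_i\lambda_i+\tfrac12c_i\big)f_i .
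\]
Since $h$ is arbitrary, $\sum_if_iv_i\equiv0$. Note that
\begin{equation}\label{eq:v}
(-\Delta-\lambda_i\rho)v_i=\lambda_i(F_i-c_i\rho f_i).
\end{equation}

\emph{Step 2: separating the index $i$.} For $n\geq0$ let
\[
G_n=\sum_i\lambda_i^n\Big(f_iv_i-\frac n2\,c_if_i^2\Big).
\]
By \eqref{eq:eig} and \eqref{eq:v}, we have $\Delta G_n=-2\rho\,G_{n+1}+H_n$, where
\[
H_n=\sum_i\lambda_i^n\big(2\nabla f_i\cdot\nabla v_i-\lambda_if_iF_i-nc_i|\nabla f_i|^2\big).
\]
Both $G_{n+1}$ and $H_n$ depend continuously on $\rho\in L^4$ in the uniform norm. Since $G_0\equiv0$, Lemma~\ref{lem:sep} and induction give $G_n\equiv0$ for all $n$.

The sequences $(\lambda_i^n)_n$ and $(n\lambda_i^n)_n$, $i\leq d$, are linearly independent. Hence $f_iv_i\equiv0$ and $c_i=0$ for each $i$. The zero set of $f_i$ has empty interior, so $v_i\equiv0$. Now \eqref{eq:v} gives $F_i\equiv0$, and $\int\rho f_iv_i=0$ gives $b_i=0$.

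\emph{Step 3: separating the indices $j$ and $k$.} Fix an isothermal chart. Let $\mathscr M$ be the set of real $d\times d$ matrices $M=M(\rho)$, depending continuously on $\rho\in L^4$, such that
\begin{equation}\label{eq:M}
\sum_{j,k}M_{jk}\,\partial f_j\,\bar\partial f_k\equiv0\qquad\text{for all }\rho\in\mathscr U .
\end{equation}
The identity $F_i\equiv0$ says that $(T_{ijk})_{j,k}\in\mathscr M$. Complex conjugation shows that $\mathscr M$ is closed under transposition.

Let $M\in\mathscr M$. Applying $\bar\partial$ to \eqref{eq:M} and using \eqref{eq:iso} gives
\[
-\tfrac14\rho_0\rho\sum_{j,k}\lambda_jM_{jk}f_j\,\bar\partial f_k+\sum_{j,k}M_{jk}\,\partial f_j\,\bar\partial^2f_k\equiv0 .
\]
By \eqref{eq:hess} and Lemma~\ref{lem:sep}, the first sum vanishes identically. Applying $\partial$ to that sum gives
\[
\sum_{j,k}\lambda_jM_{jk}\,\partial f_j\,\bar\partial f_k-\tfrac14\rho_0\rho\sum_{j,k}\lambda_j\lambda_kM_{jk}f_jf_k\equiv0 .
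\]
By Lemma~\ref{lem:sep} again, $(\lambda_jM_{jk})_{j,k}\in\mathscr M$.

It follows that $(\lambda_j^a\lambda_k^bT_{ijk})_{j,k}\in\mathscr M$ for all integers $a,b\geq0$. Since the eigenvalues are distinct, $T_{ijk}\,\partial f_j\,\bar\partial f_k\equiv0$ for each $j$ and $k$. No $f_j$ is constant on an open set, so $T_{ijk}=0$.

Thus all first partial derivatives of $P$ vanish on $\mathscr U$. By iteration, so do all higher ones, and $P=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:indep}}
Let $P\neq0$ be a polynomial with rational coefficients in the variables with indices at most $d$. Replacing $P$ by the product of its images under the sign changes $f_j\mapsto\pm f_j$, we may assume that its value does not depend on the signs of the eigenfunctions. The set of $\rho\in\mathscr C$ for which $\lambda_1,\dots,\lambda_d$ are simple and $P(\lambda,\theta)\neq0$ is open.

It is also dense. Otherwise $P(\lambda,\theta)$ would vanish in a $C^\infty$ neighborhood of some $\rho_*$ as above. By analyticity along the segments issuing from $\rho_*$, it would vanish on all of $\mathscr U$, contrary to Lemma~\ref{lem:poly}. Intersecting these sets over the countably many pairs $(d,P)$ proves Theorem~\ref{thm:indep}, and with it Theorem~\ref{thm:main}.\qed

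\section*{Appendix: Derivation of the Galerkin system from the Euler equation}

Let $g=\rho g_0$, with area form $dA=\rho\,dA_0$. A velocity field $u=\nabla^\perp\psi$ has vorticity $\omega=-\Delta_g\psi$, where $\Delta_g=\rho^{-1}\Delta$. With the convention $\nabla^\perp=(\partial_2,-\partial_1)$ in an oriented orthonormal frame, the vorticity equation $\partial_t\omega+u\cdot\nabla\omega=0$ reads
\[
\partial_t\omega\,dA=d\psi\wedge d\omega .
\]
Testing the Euler equation against $\nabla^\perp f_i$ is the same as testing this equation against $f_i$. Substituting $\omega=\sum_{j\leq d}x_jf_j$ and $\psi=\sum_{j\leq d}\lambda_j^{-1}x_jf_j$, we find
\[
\dot x_i=\sum_{j,k\leq d}\theta_{ijk}\lambda_j^{-1}x_jx_k=\theta(e_i,Dx,x),
\]
which is \eqref{eq:B}. Moreover, $\int\omega^2\,dA=|x|^2$ and $\int|u|_g^2\,dA=\langle Dx,x\rangle$. On the sphere every divergence-free field has a stream function. In positive genus the truncation omits the harmonic fields, just as the usual truncation on the flat torus omits the mean flow.

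\end{document}
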